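\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title{Deterministic Linear Equations for Minimum-Rank Recovery via Nuclear Norm Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recht, Fazel and Parrilo proved that nuclear norm minimization recovers every $m\times n$ matrix of rank $r$ from $O(r(m+n)\log mn)$ random linear measurements, with high probability. The logarithm has since been removed, but the measurements have remained random. To our knowledge, no efficient deterministic construction with $o(n^2)$ measurements was known to have this property for $n\times n$ matrices.

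We give such a construction for every rank. For $m\le n$ and $\rho=16n/r$, a deterministic polynomial-time algorithm produces
\[
r(m+n)\,(\log\rho)^{O(\log^*\!\rho\,\log\log^*\!\rho)}
\]
rank-one measurements with integer coefficients. From these, nuclear norm minimization recovers all matrices of rank at most $r$ exactly and all other matrices stably. No incoherence or positivity is assumed, and the count is within a factor $\rho^{o(1)}$ of the number of degrees of freedom.

The same method gives deterministic restricted isometries for the nuclear norm, and from the Frobenius norm into $\ell_1$. The latter answers a question of Foucart.
\end{abstract}

\noindent{\footnotesize {\bf Keywords.} rank, nuclear norm, compressed sensing, derandomization, expander graphs, randomness extractors.}

\section{Introduction}

Suppose that a matrix $X_0\in\R^{m\times n}$ of rank at most $r$ is observed through a linear map $\cA:\R^{m\times n}\to\R^p$. The standard way to reconstruct it from $b=\cA(X_0)$ is to solve the convex program
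\begin{equation}\label{eq:nnm}
\begin{array}{ll}
\mbox{minimize} & \|X\|_*\\
\mbox{subject to} & \cA(X)=b,
\end{array}
\end{equation}
where $\|X\|_*$ is the sum of the singular values. We ask for a single map $\cA$, with $p$ small, for which this succeeds on every such $X_0$. A dimension count shows that $p\ge r(m+n-r)$ is necessary.

Recht, Fazel and Parrilo~\cite{RFP} showed that a restricted isometry property (RIP) guarantees success, and that random maps have this property with high probability once $p\ge Cr(m+n)\log(mn)$. Both parts of their result have been sharpened. The optimal restricted isometry constants were found by Cai and Zhang~\cite{CZ14} and by Zhang and Li~\cite{ZL}. Cand\`es and Plan~\cite{CP} reduced the count to $Cr(m+n)$. Random rank-one measurements achieve the same order~\cite{CZ15,KRT}, and random Pauli measurements achieve it up to logarithms~\cite{Liu}.

None of these theorems identifies a particular map that works, and no efficient test is known that would certify a sampled one. Foucart~\cite[\S6]{Fou} drew attention to this gap. He knew of no simple deterministic construction that improves on the trivial order $n^2$. He also posed the problem of achieving the $\ell_1$ form of the RIP deterministically with $p\asymp n^\lambda r^\mu\ll n^2$.

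Our main result, Theorem~\ref{thm:main}, removes the randomness from the recovery theorem of~\cite{RFP}. Throughout, $1\le r\le m\le n$, logarithms are binary, and
\[
\rho=16n/r,\qquad h=\log^*\rho ,
\]
where $\log^*x$ is the number of times the logarithm must be applied to $x$ to reach a value at most $1$. In deterministic polynomial time we construct
\begin{equation}\label{eq:count}
p\le r(m+n)\,(\log\rho)^{Ch\log h}
\end{equation}
rank-one measurements for which~\eqref{eq:nnm} recovers every matrix of rank at most $r$.

The overhead in~\eqref{eq:count} depends only on $n/r$, so $p=o(n^2)$ whenever $r=o(n)$. For large ranks, for instance $r\ge n/(\log n)^{A}$ with $A$ fixed, the count is asymptotically smaller than the random count of~\cite{RFP}. It does not reach the optimal random count $O(r(m+n))$ of~\cite{CP}. We obtain that order only by allowing a small amount of randomness (Proposition~\ref{prop:random}).

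Section~\ref{sec:frames} introduces a matrix version of embeddings of $\ell_2$ into $\ell_1$. Section~\ref{sec:recovery} shows that such an embedding, combined with an expander graph, gives a map for which~\eqref{eq:nnm} succeeds. Section~\ref{sec:construction} constructs the embeddings and proves the main theorem. Section~\ref{sec:variants} derives restricted isometries and other variants, and Section~\ref{sec:discussion} lists open problems.

\subsection{What was known without random constraints?}

\paragraph{Algebraic decoding}
Forbes and Shpilka~\cite{FS} gave $O(r(m+n))$ explicit measurements that determine a matrix of rank $r$, with an efficient algebraic decoder. Their result concerns exact data and exactly low rank, and gives no guarantee for~\eqref{eq:nnm}.

\paragraph{Restricted classes of matrices}
Kech~\cite{Kech} gave explicit measurements for the convex recovery of positive semidefinite matrices. Heiman, Schechtman and Shraibman~\cite{HSS} and Bhojanapalli and Jain~\cite{BJ} sample entries along the edges of an expander, which is useful when the matrix is incoherent. Section~\ref{sec:recovery} applies their idea to blocks. Incoherence is replaced by a matrix form of the Kashin representations of Lyubarskii and Vershynin~\cite{LV}.

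\paragraph{Explicit Euclidean sections}
The closest precedent for Section~\ref{sec:construction} is Indyk's embedding of $\ell_2^n$ into $\ell_1$~\cite{Ind}; see also~\cite{GLR}. It alternates uncertainty principles and extractors for $O(\log\log n)$ rounds, and we keep this outline. Fawzi, Hayden and Sen~\cite{FHS} recast it in quantum terms, and Berta, Fawzi and Wehner~\cite{BFW} studied the corresponding notion with quantum side information. In our setting the side information is the $r$-dimensional column index.

We add two ingredients. The first is an uncertainty principle for subspaces whose cost does not depend on their dimension. The second is a recursion in which a smaller embedding supplies the seed of the extractor, in the spirit of block-source extraction~\cite{NZ}.

\section{From Euclidean Embeddings to Rank Minimization}\label{sec:frames}

We write $X'$ for the transpose, $\sigma_i(X)$ for the $i$th largest singular value, $\|X\|$ for the operator norm and $\|X\|_F$ for the Frobenius norm. We put $\langle X,Y\rangle=\Tr(X'Y)$ and $e_r(X)=\sum_{i>r}\sigma_i(X)$. The symbol $\E$ denotes a uniform average over a finite index set. The letter $C$ denotes an absolute constant that may change from line to line. An \emph{$s$-basis} is a matrix with $s$ orthonormal columns.

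An embedding of $\ell_2$ into $\ell_1$ spreads every vector over many coordinates. We need to spread every $r$-dimensional subspace over many blocks of coordinates, so that a typical block sees the whole subspace. Table~\ref{tab:dict} gives the correspondence.

\begin{table}[h]
\centering
\begin{tabular}{|l||c|c|}
\hline
{\bf object} & $z\in\R^n$ & $Z\in\R^{n\times r}$\\ \hline
{\bf coordinate} & $f_j'z$ & $F_jZ$\\ \hline
{\bf normalization} & $\E_j f_jf_j'\preceq I$ & $\E_jF_j'F_j\preceq I$\\ \hline
{\bf lower bound} & $\E_j|f_j'z|\ge\kappa\|z\|$ & $\E_j\|F_jZ\|_*\ge\kappa\|Z\|_*$\\ \hline
{\bf dual coefficients} & bounded scalars & contractions\\ \hline
\end{tabular}
\caption{\small Euclidean embeddings and their rank-$r$ counterparts.}\label{tab:dict}
\end{table}

\begin{definition}
A \emph{frame} on $\R^n$ is a list $F=(F_1,\dots,F_N)$ of matrices with $n$ columns, called \emph{blocks}, such that $\E_jF_j'F_j\preceq I$. It is \emph{tight} if equality holds. Its \emph{length} is $N$, and its \emph{redundancy} is the total number of rows divided by $n$.

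The \emph{gain} $\kappa_r(F)$ and the \emph{bias} $\beta_r(F)$ are the best constants such that
\[
\E_j\|F_jZ\|_*\ge\kappa_r(F)\|Z\|_*,\qquad
\E_j\|Z'(F_j'F_j-I)Z\|_*\le\beta_r(F)\|Z\|_F^2
\]
for all $Z\in\R^{n\times r}$. The \emph{flat bias} $\beta_r^\circ(F)$ is the best constant in the second inequality when $Z$ ranges over $s$-bases with $1\le s\le r$.
\end{definition}

Blocks may have different numbers of rows, including none. Clearly $\kappa_r\le1$ and $\beta_r^\circ\le\beta_r$.

\paragraph{Gain and bias}
Gain is what recovery requires, bias is convenient in the recursion, and flat bias is what we can estimate directly. The next lemma lets us pass between them with no dependence on $r$.

\begin{lemma}\label{lem:compare}
Every frame has the following properties.
\begin{enumerate}
\item[(a)] $1-\kappa_r\le2\sqrt{\beta_r^\circ}$.
\item[(b)] $\beta_r\le2\sqrt{2(1-\kappa_r)}\le4(\beta_r^\circ)^{1/4}$.
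\item[(c)] If $\E_j\|F_jU\|_*\ge(1-\epsilon)s$ for all $s$-bases $U$ with $s\le r$, then $\beta_r^\circ\le2\sqrt{2\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0<\eta<1$ satisfy $\beta_r^\circ\le\eta^2$; if there is no such $\eta$, the claim is trivial. For an $s$-basis $U$, the average number of eigenvalues of $U'F_j'F_jU$ below $1-\eta$ is at most $\eta s$. So, on average, at least $(1-\eta)s$ singular values of $F_jU$ are at least $1-\eta$.

Given $Z$ and $t>0$, let $U_t$ consist of the $s(t)$ left singular vectors of $Z$ whose singular values exceed $t$. Since $ZZ'\succeq t^2U_tU_t'$, we have $\sigma_i(F_jZ)\ge t\,\sigma_i(F_jU_t)$. Hence
\[
\E_j\,\#\{i:\sigma_i(F_jZ)\ge(1-\eta)t\}\ge(1-\eta)s(t).
\]
Integrating over $t>0$ gives $\E_j\|F_jZ\|_*\ge(1-\eta)^2\|Z\|_*$.

(b) Put $S=(Z'Z)^{1/2}$ and $S_j=(Z'F_j'F_jZ)^{1/2}$. Then $\|ZS\|_*=\|Z\|_F^2$ and $\|F_jZS\|_*=\|S_jS\|_*$. Choose orthogonal matrices $O_j$ so that $B_j=O_jS_j$ satisfies $\langle B_j,S\rangle=\|S_jS\|_*$. We have $\E_j\|B_j\|_F^2\le\|Z\|_F^2$, so the gain inequality for $ZS$ gives
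\[
\E_j\|B_j-S\|_F^2\le2(1-\kappa_r)\|Z\|_F^2 .
\]
Now $Z'(F_j'F_j-I)Z=(B_j-S)'B_j+S(B_j-S)$. The first bound follows from $\|AB\|_*\le\|A\|_F\|B\|_F$ and the Cauchy--Schwarz inequality. The second follows from (a).

(c) Repeat the proof of (b) with $Z=U$ and $S=I$.
\end{proof}

\paragraph{Operations on frames}
We use three elementary facts.
\begin{enumerate}
\item[(F1)] Deleting the same columns from every block gives a frame whose gain is at least as large.
\item[(F2)] If all blocks of $F$ have $k$ rows and $\tilde F$ is a frame on $\R^k$, then $(\tilde F_iF_j)_{i,j}$ is a frame with gain at least $\kappa_r(\tilde F)\kappa_r(F)$.
\item[(F3)] The frame $(I_\nu\otimes F_j)_j$ has bias at most $\beta_r(F)$.
\end{enumerate}
The first two are immediate from the definition. For the third, split $Z$ into $\nu$ groups of rows and use the triangle inequality.

\section{Frames and Recovery of Low-Rank Matrices}\label{sec:recovery}

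Let $G$ be a $d$-regular bipartite multigraph with $N$ vertices on each side, and let $\E_G$ denote the average over its edges $(i,j)$. We call $G$ a \emph{$\lambda$-expander} if
\begin{equation}\label{eq:mix}
\bigl|\E_G\langle a_i,b_j\rangle-\langle\E_ia_i,\E_jb_j\rangle\bigr|
\le\lambda\bigl(\E_i\|a_i\|^2\;\E_j\|b_j\|^2\bigr)^{1/2}
\end{equation}
for all vectors $a_i,b_j$ in a Euclidean space. This holds when the nontrivial singular values of the biadjacency matrix are at most $\lambda d$. For every $N$ and every $d\ge3$, a bipartite Ramanujan multigraph can be computed deterministically in polynomial time~\cite{MSS,Coh}. It is a $(2/\sqrt d)$-expander.

Fix a $\lambda$-expander $G$, a frame $F$ on $\R^n$ with $N$ blocks of $k$ rows each, and a number $0<\kappa\le\kappa_r(F)$. We regard $m\times n$ matrices as $n\times n$ matrices by appending zero rows, and define
\begin{equation}\label{eq:map}
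\cA(X)=\bigl(F_iXF_j'\bigr)_{(i,j)\in G}.
\end{equation}
This map consists of $p=dNk^2$ measurements of the form $u'Xv$. On its target space we use the norm $\|y\|_G=\E_G\|y_{ij}\|_*$.

\begin{theorem}\label{thm:twosided}
For every matrix $H$,
\[
\kappa^2\sum_{i\le r}\sigma_i(H)-\lambda\|H\|_*\;\le\;\|\cA(H)\|_G\;\le\;\|H\|_* .
\]
\end{theorem}

\begin{theorem}\label{thm:recovery}
Suppose $\lambda\le\kappa^2/4$. Let $X_0\in\R^{m\times n}$ be arbitrary, and let $\|\cA(X_0)-b\|_G\le\eta$. Then every minimizer $X^*$ of $\|X\|_*$ subject to $\|\cA(X)-b\|_G\le\eta$ satisfies
\[
\|X^*-X_0\|_*\le4e_r(X_0)+8\eta/\kappa^2 .
\]
\end{theorem}

Both theorems rest on the following lemma. It approximates every matrix of rank at most $r$, in operator norm, by a combination of the measurement matrices.

\begin{lemma}\label{lem:cert}
If $\rank M\le r$, there are matrices $Y_{ij}$ with $\|Y_{ij}\|\le\|M\|$ and $\|Y_{ij}\|_F\le\|M\|_F$ such that $Y=\E_G\,F_i'Y_{ij}F_j$ satisfies $\|Y-\kappa^2M\|\le\lambda\|M\|$.
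\end{lemma}

\begin{proof}
The compact convex set $\{\E_iF_i'A_i: A_i\in\R^{k\times r},\ \|A_i\|\le1\}$ has support function $Z\mapsto\E_i\|F_iZ\|_*$, which is at least $\kappa\|Z\|_*$. The set therefore contains the operator norm ball of radius $\kappa$.

Write $M=U\Sigma V'$ with $r$-bases $U,V$. Choose contractions $A_i,B_j$ with $\E_iF_i'A_i=\kappa U$ and $\E_jF_j'B_j=\kappa V$, and put $Y_{ij}=A_i\Sigma B_j'$. For unit vectors $x,y$, set $a_i=A_i'F_ix$ and $b_j=\Sigma B_j'F_jy$. Then
\[
x'(Y-\kappa^2M)y=\E_G\langle a_i,b_j\rangle-\langle\E_ia_i,\E_jb_j\rangle .
\]
Since $\E_i\|a_i\|^2\le1$ and $\E_j\|b_j\|^2\le\|M\|^2$, the claim follows from~\eqref{eq:mix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twosided}]
For unit vectors $u,v$, regularity of $G$ and Cauchy--Schwarz give $\|\cA(uv')\|_G=\E_G\|F_iu\|\|F_jv\|\le1$. The upper bound follows by summing over a singular value decomposition.

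For the lower bound, apply Lemma~\ref{lem:cert} to $M=UV'$, where $U$ and $V$ hold the first $r$ left and right singular vectors of $H$. Then
\[
\kappa^2\sum_{i\le r}\sigma_i(H)=\langle H,\kappa^2M\rangle
\le\E_G\langle F_iHF_j',Y_{ij}\rangle+\lambda\|H\|_*
\le\|\cA(H)\|_G+\lambda\|H\|_* .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}]
This is the usual null space argument, in the form given in~\cite{OMFH}. Put $H=X^*-X_0$. Mirsky's inequality~\cite{Mir} gives $\|X_0+H\|_*\ge\sum_i|\sigma_i(X_0)-\sigma_i(H)|$. Hence
\[
\|X_0\|_*\ge\|X_0+H\|_*\ge\|X_0\|_*-2e_r(X_0)+\|H\|_*-2\sum_{i\le r}\sigma_i(H).
\]
Since $\|\cA(H)\|_G\le2\eta$, Theorem~\ref{thm:twosided} bounds the last sum by $\frac14\|H\|_*+2\eta/\kappa^2$. Rearranging gives the result.
\end{proof}

The degree $d$ depends only on the gain. It remains to find frames with large gain and with $Nk^2$ close to $rn$.

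\section{Nearly Isometric Frames}\label{sec:construction}

We can now state the main result.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $1\le r\le m\le n$, runs in time polynomial in $n$ and outputs vectors $u_1,\dots,u_p\in\mathbb Z^m$ and $v_1,\dots,v_p\in\mathbb Z^n$ with the following properties. Their entries have absolute value at most $\rho^C$, and
\[
p\le r(m+n)\,(\log\rho)^{Ch\log h}.
\]
For $\cA(X)=(u_l'Xv_l)_{l\le p}$ and every $X_0\in\R^{m\times n}$, every solution $X^*$ of~\eqref{eq:nnm} with $b=\cA(X_0)$ satisfies
\[
\|X^*-X_0\|_*\le4e_r(X_0).
\]
In particular, if $\rank X_0\le r$, then $X_0$ is the unique solution of~\eqref{eq:nnm} and the unique minimum-rank solution of $\cA(X)=b$.
\end{theorem}

We deduce it from the following construction of frames. From here on, ``one can compute'' means deterministically and in time polynomial in the ambient dimension.

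\begin{theorem}\label{thm:frames}
Let $0<\epsilon\le1/2$ and $\omega=h\log(h/\epsilon)+\log^3(h/\epsilon)$. One can compute a frame $F$ on $\R^n$, with $N$ blocks of $k\le2n$ rows each, such that
\[
\kappa_r(F)\ge(1-\epsilon)^{C\log\log\rho},\qquad Nk^2\le rn\,(\log\rho)^{C\omega}.
\]
Up to one common scalar factor, the blocks have integer entries of absolute value at most $\rho^C$.
\end{theorem}

The proof has three steps. We first construct a few orthogonal matrices, most of which partly spread any given subspace. An extractor then turns partial spreading into small bias, with its seed supplied recursively. Finally we compose $O(\log\log\rho)$ of the resulting frames.

\subsection{An uncertainty principle for subspaces}

We start with a quantum expander made of signed permutations. It combines Harrow's use of Cayley graphs~\cite{Har} with Hastings's idea of adding phases to permutations~\cite{Has}.

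The input is Kassabov's theorem~\cite{Kas}: the symmetric groups have generating sets of bounded size whose Cayley graphs have spectral gap bounded away from zero. These generators are computable in polynomial time (see~\cite{Har}). After adding inverses and copies of the identity, we obtain absolute constants $g\in\mathbb N$ and $0<\lambda_0<1$ with the following property. Each symmetric group has a list of $2^g$ elements whose average, in any orthogonal representation, has norm at most $\lambda_0$ on the complement of the invariant vectors.

\begin{lemma}\label{lem:signed}
There is an absolute constant $0<\gamma\le1$ with the following property. For powers of two $2\le D\le\nu$, one can compute signed permutation matrices $T_c\in\R^{\nu\times\nu}$, indexed by $c\in\F_D$, such that $\Phi(A)=\E_cT_c'AT_c$ satisfies
\[
\|\Phi(A)\|_F\le CD^{-\gamma}\|A\|_F\qquad\mbox{whenever }\Tr A=0 .
\]
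\end{lemma}

\begin{proof}
Let $\pi$ range over the permutation matrices given by words of length $w=\lfloor(\log D)/(2g)\rfloor$ in the list above, and put $\Psi(A)=\E_\pi\pi'A\pi$. Let $J$ be the all-ones matrix. The matrices invariant under all permutations are spanned by $I$ and $J-I$. As an operator for the Frobenius norm, $\Psi$ is within $\lambda_0^w$ of the orthogonal projection $\Psi_0$ onto this span.

Let $\Delta$ be a diagonal sign matrix of trace zero. Take the $2^{2gw}$ products $\pi_1\Delta\pi_2$, and repeat each equally often to obtain $D$ matrices. Then $\Phi(A)=\Psi(\Delta\Psi(A)\Delta)$. If $\Tr A=0$, then $\Psi_0(A)$ is a multiple of $J-I$. Moreover,
\[
\Psi_0\bigl(\Delta(J-I)\Delta\bigr)=-\frac{J-I}{\nu-1}.
\]
Thus $\|\Phi(A)\|_F\le\bigl(2\lambda_0^w+1/(\nu-1)\bigr)\|A\|_F$, which proves the lemma.
\end{proof}

The next lemma gives a block analogue of mutually unbiased bases. Its error depends on the number of blocks and not on their size.

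\begin{lemma}\label{lem:unbiased}
Let $t\ge1$ be an integer, $D=2^t$ and $q=D^4$. Let $n\ge D^5$ be a power of two and $\nu=n/q$. One can compute orthogonal matrices $W_i\in\R^{n\times n}$, $i\in\F_D$, such that
\[
\Bigl|\langle W_i'AW_i,W_j'BW_j\rangle-\frac{\Tr A\,\Tr B}{n}\Bigr|\le CD^{-\gamma}\|A\|_F\|B\|_F
\]
whenever $i\ne j$ and $A,B$ are block diagonal with $q$ blocks of size $\nu$.
\end{lemma}

\begin{proof}
Let $K=\F_{D^2}$, and let $\chi:K\to\{\pm1\}$ be its canonical additive character. For $u\in K$, let $u_1,u_2$ be its coordinates in a fixed basis over $\F_D$. For $z=(u,v)\in K^2$ put
\[
f(z)=v^7+uv,\qquad S_{i,z}=\chi(if(z))\,T_{u_1+iu_2},
\]
with $T_c$ from Lemma~\ref{lem:signed}. Identify the additive group $K^2$ with $\F_2^{4t}$. Define $W_i$ to be the matrix whose $(x,z)$ block is $q^{-1/2}(-1)^{x\cdot z}S_{i,z}$. It is the product of a Walsh--Hadamard transform and a block diagonal orthogonal matrix, so it is orthogonal.

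Let $A_x$ be the diagonal blocks of $A$, and put $\hat A_a=\E_x(-1)^{x\cdot a}A_x$. Then
\[
q\sum_a\|\hat A_a\|_F^2=\|A\|_F^2,\qquad q\Tr\hat A_0=\Tr A .
\]
The $(z+a,z)$ block of $W_i'AW_i$ is $S_{i,z+a}'\hat A_aS_{i,z}$. The inner product in the statement is therefore $q\sum_a\Gamma_a$, where
\[
\Gamma_a=\E_z\bigl\langle S_{i,z+a}'\hat A_aS_{i,z},\;S_{j,z+a}'\hat B_aS_{j,z}\bigr\rangle .
\]

For $a=0$ the characters cancel. As $u$ ranges over $K$, the pair $(u_1+iu_2,\,u_1+ju_2)$ ranges over $\F_D^2$. Hence $\Gamma_0=\langle\Phi(\hat A_0),\Phi(\hat B_0)\rangle$. The map $\Phi$ fixes $I$ and preserves traces, so Lemma~\ref{lem:signed} gives
\[
\bigl|\Gamma_0-\nu^{-1}\Tr\hat A_0\Tr\hat B_0\bigr|\le CD^{-\gamma}\|\hat A_0\|_F\|\hat B_0\|_F .
\]

Now let $a=(a_1,a_2)\ne0$, and fix $u$. The expression averaged in $\Gamma_a$ depends on $v$ only through the sign $\chi(P(v))$, where
\[
P(v)=(i+j)\bigl(f(z+a)+f(z)\bigr)=(i+j)\bigl((v+a_2)^7+v^7+a_1v\bigr)+\mbox{const}.
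\]
If $a_2=0$, then $P$ has degree one and $\E_v\chi(P(v))=0$. If $a_2\ne0$, then $P$ has degree six, and its coefficient of $v^5$ is $(i+j)a_2^2\ne0$. Since $\chi(cv^6)=\chi(\sqrt c\,v^3)$, we may replace $P$ by a polynomial of degree five.

Weil's bound~\cite[Theorem 5.38]{LN} states that $|\sum_v\chi(Q(v))|\le(\deg Q-1)|K|^{1/2}$ for every polynomial $Q$ of odd degree. So in both cases
\[
|\Gamma_a|\le(4/D)\|\hat A_a\|_F\|\hat B_a\|_F .
\]
Summing over $a$ and applying Cauchy--Schwarz completes the proof.
\end{proof}

Let $W_{i,x}\in\R^{\nu\times n}$ be the $x$th block row of $W_i$. For an $s$-basis $U$, the matrices $U'W_{i,x}'W_{i,x}U$ sum to $I$ over $x$. We show that, after a small correction, each of them has small norm.

\begin{lemma}\label{lem:uncertainty}
In the setting of Lemma~\ref{lem:unbiased}, suppose $n\ge rD^5$. Let $i$ range over a set of $L$ elements of $\F_D$, where $t\ge C\log(2L)$. Let $U$ be an $s$-basis with $s\le r$, and put $M_{i,x}=U'W_{i,x}'W_{i,x}U$. Then there are matrices $\tilde M_{i,x}\succeq0$ with
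\[
\sum_x\tilde M_{i,x}=I,\qquad\|\tilde M_{i,x}\|\le2^{1-\gamma t/2},\qquad
\E_i\sum_x\|M_{i,x}-\tilde M_{i,x}\|_*\le\frac{4s}{L}.
\]
\end{lemma}

\begin{proof}
Put $\theta=D^{-\gamma/2}$. Let $M^>_{i,x}$ be the part of the spectral decomposition of $M_{i,x}$ with eigenvalues above $\theta$. Put $\mu_i=\sum_x\Tr M^>_{i,x}$ and $\mu=\sum_i\mu_i$. We claim that $\mu\le2s$.

Let $P_i$ be the block diagonal projection whose $x$th block projects onto the left singular vectors of $W_{i,x}U$ with squared singular value above $\theta$. Put $Q_i=W_i'P_iW_i$. Then $\|Q_iU\|_F^2=\mu_i$ and $\|P_i\|_F^2=\Tr P_i\le s/\theta$. For $i\ne j$, Lemma~\ref{lem:unbiased} gives
\[
\|Q_iQ_j\|_F^2=\langle Q_i,Q_j\rangle\le\frac{s^2}{\theta^2n}+CD^{-\gamma}\frac s\theta\le CD^{-\gamma/2}s\le\frac{s}{L^4}.
\]
The last step uses the assumption on $t$. Since $\|UU'\|_F=\sqrt s$, it follows that $|\Tr(U'Q_iQ_jU)|\le s/L^2$. Therefore
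\[
\mu^2=\Bigl\langle U,\sum_iQ_iU\Bigr\rangle^2\le s\Bigl\|\sum_iQ_iU\Bigr\|_F^2\le s(\mu+s),
\]
which proves the claim.

Now set
\[
\tilde M_{i,x}=M_{i,x}-M^>_{i,x}+\frac1q\sum_yM^>_{i,y}.
\]
These matrices are positive semidefinite, sum to $I$ over $x$, and have norm at most $\theta+1/q\le2\theta$. Finally, $\sum_x\|M_{i,x}-\tilde M_{i,x}\|_*\le2\mu_i$.
\end{proof}

\subsection{Long frames with small redundancy}

We use the theorem of De, Portmann, Vidick and Renner that Trevisan's extractor is sound against quantum side information. We state it in matrix form.

\begin{theorem}[{\cite[\S5.1]{DPVR}}]\label{thm:ext}
There is an absolute constant $C_0\ge1$ with the following property. Let $1\le\tau\le\alpha$ and $\ell\ge C_0\log^3(2\alpha/\zeta)$ be integers, where $0<\zeta\le1/2$. There is a function
\[
\Ext:\{0,1\}^\alpha\times\{0,1\}^\ell\to\{0,1\}^\tau,
\]
computable in time polynomial in $\alpha$, $\ell$ and $1/\zeta$, such that
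\[
\E_{y,w}\Bigl\|2^\tau\!\!\sum_{x:\,\Ext(x,y)=w}\!\!M_x-I\Bigr\|_*\le\zeta s
\]
for every $s$ and all $s\times s$ matrices $M_x\succeq0$ with $\sum_xM_x=I$ and $\|M_x\|\le2^{-C_0(\tau+\log(1/\zeta))}$.
\end{theorem}

To translate from~\cite{DPVR}, apply their strong extractor with error $\zeta/2$ to the block diagonal state with blocks $M_x/s$. Its conditional min-entropy is at least $-\log\max_x\|M_x\|$. Their construction needs min-entropy $\tau+O(\log(2\tau/\zeta))$ and a seed of $O(\log^2(2\alpha/\zeta)\log2\tau)$ bits. Surplus seed bits are ignored.

Listing all seeds would multiply the redundancy by $2^\ell$. The next lemma avoids this cost by using the block index of another frame as the seed.

\begin{lemma}\label{lem:lengthen}
There are absolute constants $0<c_1<1<C_1$ with the following property. Let $0<\epsilon\le1/2$, let $t\ge C_1\log(1/\epsilon)$ be an integer, and let $n\ge2^{5t}r$ be a power of two. Let $F$ be a tight frame on $\R^{n/2^{4t}}$ of length $2^\ell$, where $\ell\ge C_1\log^3(t/\epsilon)$ is an integer. Then there is a tight frame $F^+$ on $\R^n$ such that:
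\begin{enumerate}
\item[(a)] its length is a power of two in $[2^{c_1t},2^{2t}]$;
\item[(b)] its redundancy is at most $\epsilon^{-C_1}$ times that of $F$;
\item[(c)] $\beta_r(F^+)\le\beta_r(F)+\epsilon$.
\end{enumerate}
It can be computed from $F$ in polynomial time.
\end{lemma}

\begin{proof}
Put $\eta=(\epsilon/4)^4$, and let $L$ be the power of two in $[8/\eta,16/\eta)$. Put $c_1=\gamma/(4C_0)$ and $\tau=\lceil c_1t\rceil$. If $C_1$ is large enough, then $L\le\min(2^t,\epsilon^{-C_1})$ and Lemma~\ref{lem:uncertainty} applies. We may also assume that
\[
\gamma t/2-1\ge C_0\bigl(\tau+\log(2/\eta)\bigr),\qquad \ell\ge C_0\log^3(16t/\eta).
\]
Thus Theorem~\ref{thm:ext}, with $\alpha=4t$ and $\zeta=\eta/2$, applies to each family $(\tilde M_{i,x})_x$ of Lemma~\ref{lem:uncertainty}.

Index the blocks of $F$ by $y\in\{0,1\}^\ell$. For each of the $L$ indices $i$ and each $w\in\{0,1\}^\tau$, form $F^+_{i,w}$ by stacking the matrices
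\[
2^{(\tau-\ell)/2}F_yW_{i,x}\qquad\mbox{over all $(x,y)$ with }\Ext(x,y)=w .
\]
This frame is tight, because
\[
\E_w(F^+_{i,w})'F^+_{i,w}=\sum_xW_{i,x}'(\E_yF_y'F_y)W_{i,x}=I .
\]
Its length is $L2^\tau$. Each triple $(i,x,y)$ occurs once, so its redundancy is exactly $L$ times that of $F$. This proves (a) and (b).

For the analysis only, let $F^0$ be the tight frame obtained in the same way with every $F_y$ replaced by the identity. For $Z\in\R^{n\times r}$,
\begin{align*}
\E_{i,w}\bigl\|Z'\bigl((F^+_{i,w})'F^+_{i,w}-(F^0_{i,w})'F^0_{i,w}\bigr)Z\bigr\|_*
&\le\E_i\sum_x\E_y\bigl\|(W_{i,x}Z)'(F_y'F_y-I)W_{i,x}Z\bigr\|_*\\
&\le\beta_r(F)\,\E_i\sum_x\|W_{i,x}Z\|_F^2\\
&=\beta_r(F)\|Z\|_F^2 .
\end{align*}
Hence $\beta_r(F^+)\le\beta_r(F)+\beta_r(F^0)$.

For an $s$-basis $U$, in the notation of Lemma~\ref{lem:uncertainty},
\[
U'(F^0_{i,w})'F^0_{i,w}U=\E_y\,2^\tau\!\!\sum_{x:\,\Ext(x,y)=w}\!\!M_{i,x}.
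\]
Replace $M_{i,x}$ by $\tilde M_{i,x}$. On average over $(i,w)$, this changes the right side by at most $4s/L\le\eta s/2$ in nuclear norm. After the replacement, its average distance from $I$ is at most $\eta s/2$, by Theorem~\ref{thm:ext}. So $\beta_r^\circ(F^0)\le\eta$. Lemma~\ref{lem:compare}(b) now gives $\beta_r(F^0)\le4\eta^{1/4}=\epsilon$.
\end{proof}

Each application of the lemma increases the length so much that $O(\log^*t)$ applications suffice.

\begin{lemma}\label{lem:long}
There is an absolute constant $C_2$ with the following property. Let $0<\epsilon\le1/2$ and $t_0=C_2\log^3(1/\epsilon)$. For every integer $t\ge1$ and every power of two $n\ge2^{8t}r$, one can compute a tight frame on $\R^n$ whose length is a power of two in $[2^{c_1t},2^{2t}]$, whose bias is at most $2\epsilon\log^*t$, and whose redundancy is at most $2^{t_0}\epsilon^{-2C_1\log^*t}$.
\end{lemma}

\begin{proof}
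If $t\le t_0$, take $2^t$ copies of the identity. This frame has bias zero and redundancy at most $2^{t_0}$.

If $t>t_0$, put $\hat t=\lceil(C_1/c_1)\log^3(t/\epsilon)\rceil$. With $A=4C_1/c_1+1$ we have $\hat t\le A\log^3t+A\log^3(1/\epsilon)$. Let $\phi(t)=2A\log^3t$. Choose $C_2\ge4A$ so large that $\phi(t)\le t/2$ and $\phi(\phi(t))\le\log t$ for all $t\ge C_2$. Then
\[
\hat t\le t/2,\qquad\hat t\le\max\bigl(t_0,\phi(t)\bigr).
\]
Since $n/2^{4t}\ge2^{8\hat t}r$, we may recursively construct the frame with parameter $\hat t$ on $\R^{n/2^{4t}}$. Its length is $2^\ell$ with $\ell\ge c_1\hat t\ge C_1\log^3(t/\epsilon)$. Apply Lemma~\ref{lem:lengthen} to it.

As long as the parameter stays above $t_0$, two steps of the recursion reduce it to at most its logarithm. So Lemma~\ref{lem:lengthen} is applied at most $2\log^*t$ times, which gives the bounds on bias and redundancy.

Each step multiplies the redundancy by at most $2$ to the power of its parameter, and the parameters at least halve. The redundancy is therefore also at most $2^{2t}\le n$, so all the matrices involved have polynomial size.
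\end{proof}

\subsection{Composition}

\begin{proof}[Proof of Theorem~\ref{thm:frames}]
Let $n_0$ be the least power of two with $n_0\ge n$. By (F1), it suffices to construct the frame on $\R^{n_0}$. Put $\epsilon_0=\epsilon^2/(12h)$, and let $B$ be the least power of two with
\[
B\ge2^{C_2\log^3(1/\epsilon_0)}\,\epsilon_0^{-2C_1h-1}.
\]
Then $\log B\le C\omega$. We define powers of two $n_0>n_1>\dots>n_T\ge r$, stopping as soon as $\log(n_T/r)<(32/c_1)\log B$.

Suppose we have not stopped at $n_u$. Put $t=\lfloor\frac18\log(n_u/r)\rfloor$, so that $t\ge\frac1{16}\log(n_u/r)$ and $\log^*t\le h$. Lemma~\ref{lem:long}, with error $\epsilon_0$, gives a frame on $\R^{n_u}$ of length $N_u\in[2^{c_1t},2^{2t}]$. Its bias is at most $2h\epsilon_0$, and its redundancy is at most $\epsilon_0B$. Set
\[
n_{u+1}=Bn_u/N_u .
\]
This is a power of two and is at least $r$.

By Markov's inequality, at most an $\epsilon_0$ fraction of the blocks have more than $n_{u+1}$ rows. Replace these by zero blocks with $n_{u+1}$ rows, and pad the others with zero rows to the same size. The result is a frame with bias at most $2h\epsilon_0+\epsilon_0\le\epsilon^2/4$. By Lemma~\ref{lem:compare}(a), its gain is at least $1-\epsilon$. Furthermore,
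\[
\log\frac{n_{u+1}}r\le\log\frac{n_u}r+\log B-c_1t\le\Bigl(1-\frac{c_1}{32}\Bigr)\log\frac{n_u}r .
\]
The process therefore stops after $T\le C\log\log\rho$ rounds.

Compose these frames by (F2), using the single block $I$ if $T=0$. The composition has gain at least $(1-\epsilon)^T$. It has $N=\prod_uN_u$ blocks of $k=n_T$ rows, where $Nk=B^Tn_0$ and $k\le rB^{32/c_1}$. Thus
\[
Nk^2\le2rn\,B^{T+32/c_1}\le rn\,(\log\rho)^{C\omega}.
\]

It remains to bound the size of the output. The parameters $t$ are bounded by a geometric sequence, both from round to round and within each recursion. Their total is therefore $O(\log\rho)$, and so $N\le\rho^C$.

Each $W_i$ is $2^{-2t}$ times an integer matrix. Each use of Lemma~\ref{lem:lengthen} introduces one further common factor $2^{(\tau-\ell)/2}$, with $\tau,\ell\le t$. Hence the final blocks are $2^{-e/2}$ times integer matrices, for a common integer $0\le e\le C\log\rho$. Since $\|F_j\|\le\sqrt N$, these integers are at most $\rho^C$ in absolute value. All arithmetic can thus be done exactly in polynomial time.
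\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:frames} with $\epsilon=1/2$. Then $\omega\le Ch\log h$, and the gain is at least $\kappa=(\log\rho)^{-C}$. Take a Ramanujan multigraph of degree $d=\lceil64\kappa^{-4}\rceil$, so that $\lambda\le\kappa^2/4$. The map~\eqref{eq:map} has
\[
dNk^2\le rn\,(\log\rho)^{Ch\log h}
\]
rank-one measurements. Removing the common scalar factor makes them integral and leaves the kernel unchanged.

Theorem~\ref{thm:recovery} with $\eta=0$ gives the error bound. Any feasible matrix of rank at most $r$ is then the unique solution of~\eqref{eq:nnm}, so there is at most one such matrix.
\end{proof}

\section{Restricted isometries and other variants}\label{sec:variants}

\subsection{Deterministic restricted isometries}

A smaller $\epsilon$ in Theorem~\ref{thm:frames} gives maps that are nearly isometric on low-rank matrices. Part (a) below is a matrix version of the RIP-1 property of~\cite{BGIKS}. Part (b) answers the question in~\cite[\S6]{Fou} for unrestricted measurement matrices over $\R$.

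\begin{corollary}\label{cor:rip}
Fix $0<\delta<1$. One can compute linear maps with the following properties for all $X\in\R^{m\times n}$ of rank at most $r$.
\begin{enumerate}
\item[(a)] $(1-\delta)\|X\|_*\le\|\cA(X)\|_G\le\|X\|_*$, with
\[
p\le r(m+n)(\log\rho)^{C_\delta(\log\log\log\rho)^3}.
\]
\item[(b)] $(1-\delta)\|X\|_F\le\|\cA(X)\|_1\le(1+\delta)\|X\|_F$, with $p\le r^3n^{1+o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\eta=\delta/4$. Theorem~\ref{thm:frames}, with $\epsilon=\eta/(C\log\log\rho)$, gives a frame with $\kappa^2\ge1-\eta$ and $\omega\le C_\delta(\log\log\log\rho)^3$. Part (a) follows from Theorem~\ref{thm:twosided} with $\lambda\le\eta$.

For (b), take $\lambda\le\eta^2/r$, which requires degree $O_\delta(r^2)$. Put $\Theta=\E_G\|F_iXF_j'\|_F$, and normalize so that $\|X\|_*=1$. Then $\|X\|_F^2\ge1/r$. Lemma~\ref{lem:cert} with $M=X$ gives
\[
\kappa^2\|X\|_F^2\le\Theta\|X\|_F+\lambda\le\Theta\|X\|_F+\eta^2\|X\|_F^2 .
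\]
Hence $\Theta\ge(1-2\eta)\|X\|_F$.

For the upper bound, write $X=LR'$ with $\|L\|_F=\|R\|_F=1$. Put
\[
P_i=L'F_i'F_iL,\quad Q_j=R'F_j'F_jR,\quad a_i=(1+\eta\Tr P_i)^{1/2},\quad b_j=(1+\eta\Tr Q_j)^{1/2}.
\]
Then $\|F_iXF_j'\|_F^2=\langle P_i,Q_j\rangle$ and $\E_Ga_ib_j\le1+\eta$. We also have
\[
\E_i\|P_i/a_i\|_F^2\le1/\eta,\qquad 0\preceq\E_i(P_i/a_i)\preceq L'L,
\]
and likewise for $Q_j/b_j$ and $R'R$. By Cauchy--Schwarz and~\eqref{eq:mix},
\[
\Theta^2\le(1+\eta)\,\E_G\Bigl\langle\frac{P_i}{a_i},\frac{Q_j}{b_j}\Bigr\rangle
\le(1+\eta)\Bigl(\langle L'L,R'R\rangle+\frac\lambda\eta\Bigr)\le(1+\eta)^2\|X\|_F^2 .
\]

Indyk~\cite{Ind} gives, for fixed $\eta$, a deterministic polynomial-time construction of a linear map $E:\R^a\to\R^{a^{1+o(1)}}$ with $\|y\|\le\|Ey\|_1\le(1+\eta)\|y\|$. Apply it, with $a=k^2\le4n^2$, to each matrix $F_iXF_j'$, and divide by the number of edges. The $\ell_1$ norm of the result lies between $\Theta$ and $(1+\eta)\Theta$. The number of measurements is at most $dNk^2n^{o(1)}\le r^3n^{1+o(1)}$.
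\end{proof}

\subsection{Error in the Frobenius norm}

If the overhead may depend on $n$ instead of $n/r$, we also obtain the Frobenius error bound familiar from random maps.

\begin{corollary}
Let $\bar h=\log^*(16n)$. One can compute at most $r(m+n)(\log16n)^{C\bar h\log\bar h}$ rank-one measurements such that, for every $X_0$, every solution of~\eqref{eq:nnm} with $b=\cA(X_0)$ satisfies
\[
\|X^*-X_0\|_F\le6\,e_r(X_0)/\sqrt r .
\]
\end{corollary}

\begin{proof}
For each power of two $s\le r$, take the frame of Theorem~\ref{thm:frames} for rank $s$ with $\epsilon=1/2$. All these frames have gain at least $\kappa=(\log16n)^{-C}$. Use each in~\eqref{eq:map} with a graph of degree $\lceil4\kappa^{-4}(r/s)\log2r\rceil$, so that $\lambda\le\kappa^2\sqrt{s/(r\log2r)}$. Append these maps to the map of Theorem~\ref{thm:main}. There are at most $\log2r$ of them, and the total count is as stated.

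For $H$ in the common kernel, Theorem~\ref{thm:twosided} gives $s\,\sigma_s(H)^2\le\|H\|_*^2/(r\log2r)$. Hence
\[
\|H\|_F^2\le\sum_ss\,\sigma_s(H)^2+\sigma_r(H)\|H\|_*\le\frac2r\|H\|_*^2 .
\]
Apply this to $H=X^*-X_0$. The proof of Theorem~\ref{thm:recovery} shows that $\|H\|_*\le4e_r(X_0)$.
\end{proof}

\subsection{The optimal count with little randomness}

The overhead disappears if one small frame is chosen at random. The argument adapts the tensoring idea of Indyk and Szarek~\cite{IS}. A dense Gaussian map uses $pmn$ random variables. For bounded rank, the following map uses an arbitrarily small power of $n$.

\begin{proposition}\label{prop:random}
For every integer $T\ge1$ there is a constant $C_T$ with the following property. From at most $C_Tr^2(n/r)^{2/T}$ independent Gaussian variables one can form $p\le C_Tr(m+n)$ rank-one measurements. With probability at least $1-\exp(-r(n/r)^{1/T})$, they satisfy the error bound of Theorem~\ref{thm:main} for all $X_0$.
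\end{proposition}

\begin{proof}
Let $\epsilon>0$ be small in terms of $T$. Put
\[
K=\lceil C\epsilon^{-3}\rceil,\qquad g=\lceil(n/r)^{1/T}\rceil,\qquad k=Kr,\qquad a=kg .
\]
Let $\Xi_1,\dots,\Xi_{Kg}$ be $k\times a$ matrices with independent $\mathcal N(0,1/k)$ entries. We use Gaussian concentration and the standard bounds on extreme singular values~\cite{DS}. Outside an event of probability $\exp(-a)$, we have $\E_j\Xi_j'\Xi_j\preceq(1+\epsilon)^2I$.

For a fixed $s$-basis $U$ with $s\le r$, the variable $\E_j\|\Xi_jU\|_*$ has mean at least $(1-\sqrt{s/k})s\ge(1-\epsilon)s$. It is a $\sqrt{s/(Ka)}$-Lipschitz function of standard Gaussians. So it falls below $(1-2\epsilon)s$ with probability at most $\exp(-\epsilon^2Kas/2)$.

The $s$-bases have an $\epsilon$-net in operator norm of size at most $(3/\epsilon)^{as}$. The union of the bad events over all these nets has probability at most $\exp(-a)$. Outside both exceptional events, $F_j=\Xi_j/(1+\epsilon)$ is a frame with $\E_j\|F_jU\|_*\ge(1-5\epsilon)s$ for every $s$-basis $U$ with $s\le r$.

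By Lemma~\ref{lem:compare} and (F3), each frame $(I_{g^u}\otimes F_j)_j$ then has gain at least $1-C\epsilon^{1/16}\ge1-1/(2T)$. Its blocks map $\R^{kg^{u+1}}$ to $\R^{kg^u}$. Compose these frames for $u=T-1,\dots,0$, and restrict to $\R^n$. The result has gain at least $1/2$, and
\[
Nk^2=(Kg)^Tk^2\le C_Trn .
\]
Theorem~\ref{thm:recovery} with $d=1024$ completes the proof. The construction uses $Ka^2$ Gaussian variables.
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

Uniform recovery by nuclear norm minimization can be guaranteed deterministically, at every rank, with nearly the minimal number of measurements. The result is asymptotic. The constants inherited from the expanders and extractors are large, and we make no claim for matrices of practical size.

\paragraph{Removing the overhead}
The factor $h\log h$ in~\eqref{eq:count} comes from the depth of the recursion in Lemma~\ref{lem:long}. Frames of length $\rho^{\Omega(1)}$ with bounded redundancy and small constant bias would make the overhead polylogarithmic. A bounded overhead by this route would require more. Already for $r=1$, it would give an explicit embedding of $\ell_2^n$ into $\ell_1^{O(n)}$ with bounded distortion, which to our knowledge remains open.

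\paragraph{The Euclidean restricted isometry property}
Corollary~\ref{cor:rip} measures $\cA(X)$ in norms of $\ell_1$ type. We have not constructed maps with the original Euclidean RIP of~\cite{RFP}, which our recovery proof does not use. It would also be interesting to reduce the factor $r^3$ in Corollary~\ref{cor:rip}(b) to $r$.

\paragraph{Noise}
Theorem~\ref{thm:recovery} controls noise in the norm $\|\cdot\|_G$. We do not know whether deterministic maps with a comparable number of measurements can attain the minimax bounds for Gaussian noise proved in~\cite{CP}.

\end{document}
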